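# Rigidity of Arthur packets for similitude groups and the cohomological discrete spectrum of GSp(2n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bin Xu constructed Arthur packets for quasisplit $GSp(2n)$ and $GO(2n)$ over a $p$-adic field. For every Arthur parameter, we determine all stable virtual characters lying over the packet of the classical group. It follows that Xu's packets are characterized by stability alone. We deduce Arthur's multiplicity formula for $GSp(2n)$ for all cohomological parameters, tempered or not, over any number field with a real place.

## 1. Introduction

### Notation

Let $G$ be $Sp(2n)$ or a quasisplit $SO(2n,\eta)$ over $F$. Let $\tilde G$ be the connected similitude group, $\mu$ its similitude character, and $Z$ the group of scalars. As in [X24], representations and parameters are taken modulo the outer automorphism $\theta_0$ coming from $O(2n)$. Test functions are $\theta_0$-invariant at every place, and characters are averaged over $\theta_0$.

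A *virtual character* is a finite complex combination of irreducible characters. A *twist* is a twist by a character of $\mu$. A representation $\tilde\pi$ of $\tilde G$ *lies over* a set $\Pi$ if the constituents of $\tilde\pi|_G$ belong to $\Pi$.

For local $F$, let $X$ be the character group of $\mu(\tilde G(F))/F^{\times2}$. For global $F$, let $X$ be the character group of $\mu(\tilde G(\mathbb A))/\mathbb A^{\times 2}$, and let $Y\subset X$ consist of the automorphic characters. The stabilizer of $\tilde\pi$ in $X$ is $X(\tilde\pi)$.

For an Arthur parameter $\psi$ of $G$ we use Arthur's $\Pi_\psi$, $\mathcal S_\psi$, $s_\psi$, $\langle s,\pi\rangle$ and $\epsilon_\psi$ [Ar]. If $s\in\mathcal S_\psi$ is represented by an involution, let $\alpha(s)\in X$ be the determinant of $\psi$ on its $(-1)$-eigenspace. Then
$$\langle s,\pi^g\rangle=\alpha(s)(g)\,\langle s,\pi\rangle\qquad(g\in\tilde G)\tag{1}$$
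(see [X16, Lemma 3.13] and the proof of [X24, Lemma 6.1]). So $\langle s,\tilde\pi\rangle$ is well defined on $\mathcal S_{\tilde\psi}=\ker\alpha$.

### Known results

Let $F$ be $p$-adic. The main theorem of [X24] (Theorems 1.2 and 6.4) gives a set $\Pi_{\tilde\psi}$ of irreducible representations of $\tilde G(F)$, with a prescribed central character, such that:

- (i) $\sum_{\tilde\pi\in\Pi_{\tilde\psi}}\tilde\pi|_G=\sum_{\pi\in\Pi_\psi}\pi$;
- (ii) $\Theta_{\tilde\psi}=\sum\langle s_\psi,\tilde\pi\rangle\tilde\pi$ is stable;
- (iii) the ordinary and twisted endoscopic character identities hold.

Properties (i) and (ii) are known to determine the packet up to twist in two cases. One is tempered $\psi$ [X18]. The other is $\psi$ of good parity whose Jordan blocks $(\rho,A,B,\zeta)$, for each $\rho$, have a common sign and can be ordered with $A$ and $B$ both nondecreasing [X24, Theorem 8.1]. For general $\psi$, uniqueness was known only under (iii).

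For classical groups, one-dimensionality of the stable combinations in $\Pi_\psi$ ("atomic stability") is proved in [CHLLRX], assuming a conjecture on Aubert duality of ABV-packets. Ciubotaru and Okada [CO] characterize microlocal Arthur distributions under hypotheses that include the Kazhdan–Lusztig formula and the compatibility of Fourier transform with Aubert duality. They apply this to unipotent representations.

Globally, the multiplicity formula for $\tilde G$ is Conjecture 1.1 of [X24]. Xu proved it for generic parameters [X21], and Gee and Taïbi proved Arthur's formula for $GSp(4)$ [GT]. I know of no proof for nongeneric parameters in general rank.

### New results

Write $\Theta_\psi=\Theta_{\tilde\psi}|_G$ for Arthur's stable character.

**Theorem A.** *Let $F$ be $p$-adic and let $\psi$ be any Arthur parameter of $G$.*

1. *Every stable virtual character of $\tilde G(F)$ lying over $\Pi_\psi$ is a linear combination of twists of $\Theta_{\tilde\psi}$.*
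2. *Let $\Sigma$ be a set of irreducible representations lying over $\Pi_\psi$, no two of which are twists of each other. If $\Sigma$ supports a nonzero stable virtual character, then $\Sigma$ is a twist of $\Pi_{\tilde\psi}$. In particular, (i) and (ii) determine the packet up to twist.*
3. *Every stable virtual character of $G(F)$ supported on $\Pi_\psi$ is a multiple of $\Theta_\psi$.*

This follows from an inequality. For an $L$-parameter $\phi=\bigoplus\phi_i|\cdot|^{c_i}$, with $\phi_i$ bounded and $c_i$ real, put
$$e(\phi)=\sum c_i^2\dim\phi_i .$$
The infinitesimal character $\lambda_\phi(w)=\phi(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$ is itself a parameter, so $e(\lambda_\phi)$ is defined. For a representation of $GL_N$ or $G$, define $e$ and $\lambda$ through its $L$-parameter. For $\tilde G$, use the restriction to $G$. For a virtual character $\Theta$, let $e(\Theta)$ be the maximum of $e$ over its constituents. Let $D$ be the Aubert involution.

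**Theorem B.** *Let $\Theta\ne0$ be a stable virtual character of $G(F)$ or $\tilde G(F)$, all of whose constituents have the same $\lambda$. Then*
$$e(\Theta)+e(D\Theta)\ge e(\lambda).$$

Stability is essential: the inequality fails for a supercuspidal representation whose parameter is nontrivial on $SL_2$.

Now let $F$ be a number field and $\psi$ a discrete parameter of $G$. Fix a unitary character $\tilde\zeta$ of $Z(F)\backslash Z(\mathbb A)$ extending the central character of $\Pi_\psi$. Let $m(\cdot)$ denote multiplicity in $L^2_{\mathrm{disc},\psi}(\tilde G,\tilde\zeta)$.

**Theorem C.** *Let $V$ be a finite set of finite places and $\sigma$ an irreducible representation of $\tilde G(\mathbb A^V)$. Suppose $\tilde\pi,\tilde\pi'\in\bigotimes_{v\in V}\Pi_{\tilde\psi_v}$ define the same character of $\mathcal S_{\tilde\psi}$. Put $X'=X(\tilde\pi)X(\tilde\pi')$. Then*
$$\sum_{\varpi\in X'\tilde\pi}m(\varpi\otimes\sigma)=\sum_{\varpi\in X'\tilde\pi'}m(\varpi\otimes\sigma).$$

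Call a parameter of $Sp(2n)$ *cohomological* if its infinitesimal character at each archimedean embedding has $2n+1$ distinct integer eigenvalues.

**Theorem D.** *Let $F$ have a real place, let $\tilde G=GSp(2n)$, and let $\psi$ be cohomological. There is a global packet $\Pi=\bigotimes'\Pi_v$, whose finite components are Xu's packets, such that*
$$L^2_{\mathrm{disc},\psi}(\tilde G,\tilde\zeta)\cong\bigoplus_{\omega\in Y/\alpha(\mathcal S_\psi)}\ \bigoplus_{\substack{\tilde\pi\in\Pi\\ \langle\cdot,\tilde\pi\rangle=\epsilon_\psi|_{\mathcal S_{\tilde\psi}}}}\tilde\pi\otimes\omega .$$
*If $F$ has at least two real places, $\Pi$ is unique up to twisting by $Y$. Otherwise it is unique up to $Y$ and the sign character at the real place.*

The local packets for archimedean or unbounded $\psi_v$ are defined in §6. Theorem D is the formula of [X24, Conjecture 1.1] for these parameters. For the remaining nongeneric cases of that conjecture I prove only Theorem C. Like [X24], the proofs rely on Arthur's classification [Ar, AGIKMS] and the stabilized trace formulas [MW2]. No further hypothesis is made.

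The idea of combining two dual support conditions appears for $GL_N$ in work of Cunningham–Ray, Riddlesden and Lo (see [Lo]), and it underlies [CO] and [CHLLRX]. Lemma 1 is an instance of Kempf's optimality argument, and [CO] also compares lengths of neutral elements. The main new local step is the Pfaffian computation of §4. It controls the stable characters of $\tilde G$ that restriction to $G$ does not detect.

## 2. Background

In §§2–5, $F$ is $p$-adic. Parameters of $G$ are viewed as $N$-dimensional orthogonal representations, and $\nu_a$ is the irreducible $a$-dimensional representation of $SL_2$. Let $X(\phi)\subset X$ be generated by the determinants of the irreducible orthogonal summands of $\phi$. Let $\Theta_\phi$ be the sum of the standard modules of the $L$-packet of $\phi$, and define $\Theta_{\tilde\phi}$ likewise.

We have $D\pi=\pm\hat\pi$ with $\hat\pi$ irreducible. The involution $D$ commutes with twisting, with restriction to $G$ and, up to sign, with induction. It preserves cuspidal supports and stability [Au, Hi]. We also use the following results.

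**(F1)** Every constituent $\pi'\neq\pi$ of the standard module of $\pi$ has $e(\pi')<e(\pi)$ [BW, XI.2].

**(F2)** The $\Theta_\phi$ form a basis of the stable virtual characters of $G$. Twisted transfer to $GL_N$ sends $\Theta_\phi$ to the twisted character of the standard module of $\phi$ [Ar, §2.2]. Up to sign, it carries $D$ to the twisted Aubert involution. The latter sends the twisted character of an irreducible self-dual $\tau$ to that of $\hat\tau$, up to sign [X17, Appendix A], [AGIKMS, §4.1 and Appendix B].

**(F3)** The lifts $\tilde\phi$ of $\phi$ to $\tilde G$ form one orbit under twisting. There is a twist-equivariant Langlands correspondence for $\tilde G$ with these properties [X24, §§3, 5 and (7.2)]:

- The stabilizer of $\tilde\phi$, and of each member of its packet, is $X(\phi)$.
- $\Theta_{\tilde\phi}|_G=\Theta_\phi$, and the $\Theta_{\tilde\phi}$ are compatible with parabolic induction.
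- The infinitesimal character $\tilde\lambda$ depends only on the cuspidal support and is compatible with induction.

The $\Theta_{\tilde\phi}$ form a basis of the stable virtual characters of $\tilde G$. This is shown in the proof of [X24, Lemma 9.3], where the expansion uses only the stability of the character being expanded.

**(F4)** Let $\hat\psi$ be $\psi$ with its two $SL_2$'s exchanged, and let $\pi\in\Pi_\psi$.

- $\pi$ has infinitesimal character $\lambda_\psi=\lambda_{\phi_\psi}$, and $\hat\pi\in\Pi_{\hat\psi}$ [X17].
- Either $\pi\in\Pi_{\phi_\psi}$ or $e(\pi)<e(\phi_\psi)$ [X24, Lemma 9.2].
- For some lift $\tilde\phi$ of $\phi_\psi$, we have $e(\Theta_{\tilde\psi}-\Theta_{\tilde\phi})<e(\phi_\psi)$ [X24, Lemma 9.3]. Here $e(0)=-\infty$.
- $X(\phi_\psi)$ fixes every member of $\Pi_{\tilde\psi}$ [X24, Lemma 6.3].

The references for (F1) and (F4) give strict inequalities $\xi'<\xi$ between dominant exponents in the dominance order. These suffice, since $\|\xi\|^2-\|\xi'\|^2=\|\xi-\xi'\|^2+2(\xi-\xi',\xi')>0$.

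Regard $e$ as a filtration. Call a basis $(v_i)$ *adapted* if $e(\sum c_iv_i)=\max_{c_i\neq0}e(v_i)$. By (F1), the bases $(\Theta_\phi)$ and $(\Theta_{\tilde\phi})$ are adapted.

For $\psi=\rho\otimes\nu_a\otimes\nu_b$ with $d=\dim\rho$, one computes $e(\phi_\psi)=dab(b^2-1)/12$ and $e(\lambda_\psi)=dab(a^2+b^2-2)/12$. Hence, for every $\psi$,
$$e(\phi_\psi)+e(\phi_{\hat\psi})=e(\lambda_\psi).\tag{2}$$

## 3. General linear and classical groups

**Lemma 1.** *If $\tau$ is an irreducible representation of $GL_N(F)$ with infinitesimal character $\lambda$, then $e(\tau)+e(\hat\tau)\ge e(\lambda)$.*

*Proof.* All three terms are additive over cuspidal lines. So assume $\tau$ is supported on one line $\rho|\cdot|^{x+\mathbb Z}$, with $\rho$ unitary and $x$ real, and divide $e$ by $\dim\rho$.

The multisegment of $\tau$ is the Jordan type of an operator $u$ of degree $1$ on an $(x+\mathbb Z)$-graded space. By [MW1], the multisegment of $\hat\tau$ is the Jordan type of an operator $u'$ of degree $-1$ that commutes with $u$.

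Let $C$ act on each Jordan block of $u$ by the midpoint of its segment. Then $e(\tau)=\operatorname{tr}C^2$. The grading operator is $C+H/2$, where $H$ is a neutral element for $u$. The centralizer of $u$ has nonnegative $H$-weights. Hence $u'$ lowers the increasing filtration by eigenvalues of $C$ by at least $1$.

Give the successive vectors in a Jordan block of $u'$ of length $\ell$ the weights $\frac{\ell-1}2,\dots,-\frac{\ell-1}2$. This defines a second increasing filtration, for which $u'^{\,2k}:\mathrm{gr}_k\to\mathrm{gr}_{-k}$ is bijective for $k>0$. Choose a basis adapted to both filtrations, with degrees $c_i$ and $k_i$ respectively.

A nonzero term in the determinant of this bijection matches each $i$ having $k_i=k$ with an $i'$ having $k_{i'}=-k$ and $c_{i'}\le c_i-2k$. Thus $k_ic_i+k_{i'}c_{i'}\ge k_i^2+k_{i'}^2$. Summing gives $\sum k_ic_i\ge\sum k_i^2$. By Cauchy–Schwarz,
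$$e(\tau)=\sum c_i^2\ge\sum k_i^2=\sum_{\text{blocks of }u'}\frac{\ell^3-\ell}{12}=e(\lambda)-e(\hat\tau).\qquad\square$$

**Proof of Theorem B for $G$.** By (F1) and (F2), twisted transfer is injective, and $e(\Theta)$ is the maximum of $e(\tau)$ over the irreducible $\tau$ occurring in the transfer of $\Theta$. Choose any such $\tau$. Its infinitesimal character is $\lambda$, and $\hat\tau$ occurs in the transfer of $D\Theta$. So $e(\Theta)+e(D\Theta)\ge e(\tau)+e(\hat\tau)\ge e(\lambda)$. $\square$

## 4. A Pfaffian inequality

Fix an irreducible orthogonal representation $\rho$ of $W_F$. Let $R_\rho$ be the complexified Grothendieck ring of representations of general linear groups supported on $\rho|\cdot|^{\mathbb Z}$. Write $f\mapsto f^t$ for the Zelevinsky involution, which is a ring automorphism.

For $i,j\in\frac12+\mathbb Z$, let $x_{ij}$ be the essentially square-integrable representation of the segment $[\frac12-j,\,i-\frac12]$. This segment has length $i+j$ and midpoint $(i-j)/2$. Put $x_{ij}=1$ if $i+j=0$, and $x_{ij}=0$ if $i+j<0$. Then $R_\rho$ is the polynomial ring on the $x_{ij}$ with $i+j>0$, and $x_{ij}^\vee=x_{ji}$. Define
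$$\mathcal P_\rho=R_\rho\big/\big(x_{ij}-(-1)^{i+j}x_{ji}\big)=\mathbb C[x_{ij}:i>|j|].$$
The involution $t$ preserves cuspidal support and commutes with contragredients, so it descends to $\mathcal P_\rho$.

A monomial corresponds to a parameter $\varphi$. Let $\mathcal P_\rho(\Lambda)$ be spanned by the monomials with $\lambda_\varphi\oplus\lambda_\varphi^\vee=\Lambda$. This space is $t$-stable. Filter it by declaring the monomials adapted, with values $e(\varphi\oplus\varphi^\vee)$.

**Lemma 2.** *For $0\ne f\in\mathcal P_\rho(\Lambda)$ we have $e(f)+e(f^t)\ge e(\Lambda)$.*

*Proof.* Divide $e$ by $\dim\rho$, and grade $\mathcal P_\rho$ by $\deg=e(\Lambda)$. The odd function $\gamma(i)=(4i^3-i)/6$ satisfies $\gamma(k+\frac12)-\gamma(k-\frac12)=2k^2$. Hence $\deg x_{ij}=\gamma(i)+\gamma(j)$.

Put $\kappa(\ell)=(\ell^3-\ell)/6$ and $h(x_{ij})=\kappa(i+j)$. Extend $h$ additively to monomials, and to polynomials by taking the minimum. Then $h(fg)=h(f)+h(g)$, and $e=\deg-h$ on homogeneous elements. We must prove
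$$h(f)+h(f^t)\le\deg f.\tag{3}$$

*Step 1: Pfaffians.* The matrix $y_{ij}=(-1)^{j-1/2}x_{ij}$ is skew-symmetric over $\mathcal P_\rho$. For an index set $I$ of even size, its Pfaffian $\mathrm{Pf}(I)$ is homogeneous of degree $\sum_{i\in I}\gamma(i)$. For even $a,b\ge2$ put $p=(a-b+1)/2$, $q=(a+b-1)/2$, and
$$I_{ab}=\{p,p+1,\dots,q\},\qquad J_{ab}=\{p-1\}\cup\{p+1,\dots,q\}.$$
Let $P_{ab}=\mathrm{Pf}(I_{ab})$, $Q_{ab}=\mathrm{Pf}(J_{ab})$ and $P_{a0}=1$.

Set $u_{ab}=x_{q,p}$ and $w_{ab}=x_{q,p-1}$. Their pairs $(i+j,i-j)$ are $(a,b-1)$ and $(a-1,b)$. Since $i+j$ and $i-j$ always have opposite parity, these elements list each variable of $\mathcal P_\rho$ exactly once.

*Step 2: a Laurent property.* We have $I_{ab}\setminus\{p,q\}=I_{a,b-2}$. Expanding the Pfaffians gives
$$P_{ab}=\pm u_{ab}P_{a,b-2}+\cdots,\qquad Q_{ab}=\pm w_{ab}P_{a,b-2}+\cdots.$$
The omitted terms involve only variables with smaller $i-j$ than the displayed one. By induction on $i-j$, every element of $\mathcal P_\rho$ becomes a polynomial in the $P$'s and $Q$'s after multiplication by a monomial in the $P$'s.

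*Step 3: initial terms.* The nonzero terms of $\mathrm{Pf}(I)$ correspond to the matchings of $I$ with nonnegative pair sums. The total of these sums is fixed, and $\kappa$ is strictly convex on $\mathbb Z_{\ge0}$.

For $I_{ab}$, the minimum of $h$ is therefore attained only when all sums equal $a$. For $J_{ab}$, it is attained only for the sums $a,\dots,a,a-1$, which forces $p-1$ to be matched with $q$. So $P_{ab}$ and $Q_{ab}$ have the unique initial monomials
$$u_{a2}u_{a4}\cdots u_{ab}\qquad\text{and}\qquad u_{a2}u_{a4}\cdots u_{a,b-2}\,w_{ab}.$$
These are multiplicatively independent. Hence, for distinct monomials $M$ in the $P$'s and $Q$'s,
$$h\Big(\sum c_MM\Big)=\min_{c_M\ne0}h(M).\tag{4}$$

*Step 4: duality.* Let $\Omega=\{-q,\dots,q\}$. The unitriangular matrix $(x_{i,-k})_{i,k\in\Omega}$ has inverse $((-1)^{i-k}x^t_{i,-k})$. This is the alternating-sum formula for the dual of a segment. Jacobi's identity for complementary minors gives
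$$\det(x^t_{ij})_{i,j\in I}=\pm\det(x_{ij})_{i,j\in I^*},\qquad I^*=\Omega\setminus(-I).$$
Directly, $I_{ab}^*=I_{ba}$ and $J_{ab}^*=J_{ba}$. Up to sign, these determinants are squares of Pfaffians, and $\mathcal P_\rho$ is a domain. Therefore
$$P_{ab}^t\in\mathbb C^\times P_{ba},\qquad Q_{ab}^t\in\mathbb C^\times Q_{ba}.\tag{5}$$

*Step 5: degrees.* We have $h(P_{ab})=ab(a^2-1)/12$. The initial monomial of $P_{ab}$ has $\varphi\oplus\varphi^\vee=\phi_{\rho\otimes\nu_a\otimes\nu_b}$, so
$$\deg P_{ab}=ab(a^2+b^2-2)/12=h(P_{ab})+h(P_{ba}).$$
Also $h(Q_{ab})=h(P_{ab})-a(a-1)/2$ and $\deg Q_{ab}=\deg P_{ab}-(a-b)^2/2$. Thus
$$\deg Q_{ab}-h(Q_{ab})-h(Q_{ba})=ab-\tfrac{a+b}2>0 .$$
So (3) holds for every monomial in the $P$'s and $Q$'s, with equality for monomials in the $P$'s.

Finally, use Step 2 to write $M_0f=\sum c_MM$, where $M_0$ is a monomial in the $P$'s and every $M$ has degree $\deg(M_0f)$. For any $M$ that occurs, (4) and (5) give
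$$h(M_0f)+h((M_0f)^t)\le h(M)+h(M^t)\le\deg(M_0f).$$
Subtracting $h(M_0)+h(M_0^t)=\deg M_0$ proves (3). $\square$

## 5. Proofs of Theorems B and A

**Proof of Theorem B for $\tilde G$.** By (F3), the components of $\Theta$ at the various lifts $\tilde\lambda$ of $\lambda$ are stable. The group $X(\lambda)$ acts on the space of stable virtual characters with infinitesimal character $\tilde\lambda$. For a character $\delta$ of $X(\lambda)$, let $W_\delta$ be the eigenspace and $\mathrm{pr}_\delta$ the projector.

These projections commute with $D$ and do not increase $e$. So we may assume $\Theta\in W_\delta$.

The lifts of $\phi$ with infinitesimal character $\tilde\lambda$ form a torsor under $X(\lambda)/X(\phi)$. Hence $W_\delta$ has an adapted basis $\mathrm{pr}_\delta\Theta_{\tilde\phi}$, with one element for each $\phi$ such that
$$\lambda_\phi=\lambda,\qquad\delta|_{X(\phi)}=1.\tag{6}$$
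If $\delta=1$, restriction to $G$ takes this basis to $(\Theta_\phi)$ and commutes with $D$. The result then follows from §3.

In general, let $\mathcal B$ be the set of irreducible orthogonal $\rho\subset\lambda$ with $\delta(\det\rho)=-1$. Write $\lambda=\lambda'\oplus\bigoplus_{\rho\in\mathcal B}\Lambda_\rho$, where $\Lambda_\rho$ is the part on the line $\rho|\cdot|^{\mathbb Z}$.

A self-dual summand $\rho\otimes\nu_a$ has determinant $(\det\rho)^a$. So the second condition in (6) says that $\phi$ has no self-dual irreducible summand on these lines. Equivalently,
$$\phi=\varphi\oplus\phi'\oplus\varphi^\vee,$$
where $\varphi$ is a uniquely determined monomial of $\bigotimes_{\mathcal B}\mathcal P_\rho(\Lambda_\rho)$ and $\lambda_{\phi'}=\lambda'$. Since $W_\delta\neq0$, it follows that $\lambda'$ is a parameter for a group $G'$ with $GL_r\times\tilde G'$ a Levi subgroup of $\tilde G$. If $G'$ is trivial, we take $\tilde G'=GL_1$ and $\mu=\mathrm{id}$. Note that $X(\lambda')\subset\ker\delta$.

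Let $\omega_\tau$ be the central character of $\tau$, and put
$$\tau*\Theta'=\tau\rtimes(\Theta'\otimes|\omega_\tau|^{-1/2}).$$
Conjugation by the Weyl element acting as $(g,g')\mapsto(\mu(g')\,{}^tg^{-1},g')$ shows that $\tau\rtimes\Theta'=\tau^\vee\rtimes(\Theta'\otimes\omega_\tau)$. Therefore
$$x_{ij}*\Theta'=(x_{ji}*\Theta')\otimes(\det\rho)^{i+j}.\tag{7}$$

Consider the $\tau$ with $\lambda_\tau\oplus\lambda_\tau^\vee=\bigoplus\Lambda_\rho$. Choose the lift $\tilde\lambda'$ so that, for one such $\tau$, the operation $\tau*$ carries $\tilde\lambda'$ to $\tilde\lambda$. The same then holds for all of them. Indeed, their cuspidal supports differ by dualizing entries, and by (7) this only twists $\tilde\lambda$ by elements of $X(\lambda)$.

Let $W_1'$ be the trivial eigenspace for $(\tilde G',\tilde\lambda')$. By (7), the map $\tau\otimes\Theta'\mapsto\mathrm{pr}_\delta(\tau*\Theta')$ descends to
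$$\Phi:\ \bigotimes_{\rho\in\mathcal B}\mathcal P_\rho(\Lambda_\rho)\otimes W'_1\longrightarrow W_\delta .$$
It sends $\varphi\otimes\mathrm{pr}_1\Theta_{\tilde\phi'}$ to $\pm\mathrm{pr}_\delta\Theta_{\tilde\phi}$, and $e(\phi)=e(\varphi\oplus\varphi^\vee)+e(\phi')$. So $\Phi$ is an isomorphism of filtered spaces. Up to one overall sign, it carries $t\otimes D$ to $D$.

In each tensor factor, choose a basis adapted both to $e$ and to $e$ composed with the involution. Such a basis exists for any two filtrations. The product basis is adapted to both filtrations of $W_\delta$. By Lemma 2 and the case $\delta=1$, each of its elements $v$ satisfies
$$e(v)+e(Dv)\ge\sum e(\Lambda_\rho)+e(\lambda')=e(\lambda).$$
If $v$ occurs in $\Theta$, then $e(\Theta)\ge e(v)$ and $e(D\Theta)\ge e(Dv)$. $\square$

**Proof of Theorem A.** Let $\Theta$ be stable and lie over $\Pi_\psi$. Expand it in the basis $(\Theta_{\tilde\phi})$. By (F4), every term has $e(\phi)\le e(\phi_\psi)$. If equality holds, the $L$-packet of $\tilde\phi$ occurs in $\Theta$ by (F1), so $\phi=\phi_\psi$.

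By (F4) we can remove these terms by subtracting a combination of twists of $\Theta_{\tilde\psi}$. The remainder $\Theta'$ is stable and lies over $\Pi_\psi$. It satisfies
$$e(\Theta')<e(\phi_\psi),\qquad e(D\Theta')\le e(\phi_{\hat\psi}),$$
the second inequality because $D\Theta'$ lies over $\Pi_{\hat\psi}$. By (2) and Theorem B, $\Theta'=0$. This proves part 1. The same argument on $G$ proves part 3.

For part 2, write the given stable character as $\sum c_\omega\Theta_{\tilde\psi}\otimes\omega$, with $\omega$ taken modulo $X(\phi_\psi)$. Choose $\tilde\pi^0\in\Pi_{\tilde\psi}$ lying over $\Pi_{\phi_\psi}$. Its stabilizer is exactly $X(\phi_\psi)$, so $\tilde\pi^0\otimes\omega$ has coefficient $c_\omega$. Hence exactly one $c_\omega$ is nonzero, and $\Sigma\supset\Pi_{\tilde\psi}\otimes\omega$. This packet meets every twist class over $\Pi_\psi$, so equality holds. $\square$

## 6. Local input for the trace formula

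### Unbounded parameters

At a finite place, the localization of a global parameter has the form $\psi=\psi_1\oplus\psi_0\oplus\psi_1^\vee$. Here $\psi_0$ is bounded, and the exponents $x$ of $\psi_1$ satisfy $0<|x|<\frac12$. The cuspidal lines of $\psi_1$ are not self-dual and differ from those of $\psi_0$. We may choose $\psi_1$ to share no line with $\psi_1^\vee$.

Let $\tau$ be the irreducible representation attached to $\psi_1$. Then $\Pi_\psi=\tau\rtimes\Pi_{\psi_0}$, and these induced representations are irreducible (Mœglin; see [HLL]). Put $\Pi_{\tilde\psi}=\tau\rtimes\Pi_{\tilde\psi_0}$.

Theorem A(1) remains true. There is nothing to prove if the smaller group is a torus. Otherwise, the geometric lemma shows that the coefficient of $\tau$ in the Jacquet module of $\tau\rtimes\Theta_0$ is $\Theta_0$. Jacquet modules preserve stability [Hi], so stability of $\tau\rtimes\Theta_0$ implies that of $\Theta_0$.

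The identities (iii) persist because transfer commutes with induction. The smallest stabilizer in the packet is still $X(\phi_\psi)=X(\phi_{\psi_0})$. At almost all places it is attained by the unramified member, which lies over $\Pi_{\phi_\psi}$.

### Archimedean places

Let $\psi$ be a cohomological parameter of $Sp(2n)$. Integrality and the bound $|x|<\frac12$ force $\psi_v$ to be bounded for $v\mid\infty$. Let $\Pi_v$ be any set of representatives for the $X_v$-orbits of representations that lie over $\Pi_{\psi_v}$ and have central character $\tilde\zeta_v$.

At a complex place, $\mathcal S_{\psi_v}=1$ and $\Pi_v$ is a singleton [MR]. At a real place,
$$\psi_v=\chi\otimes\nu_{b_0}\oplus\bigoplus_{i=1}^k\rho_i\otimes\nu_{b_i},$$
with $\chi$ a character, each $\rho_i$ irreducible of dimension two, and all summands distinct.

By [AMR], $\Pi_{\psi_v}$ is the Adams–Johnson packet [AJ]. Its members $\pi_p$, for $0\le p_i\le b_i$, are cohomologically induced from $\prod U(p_i,b_i-p_i)\times Sp(b_0-1,\mathbb R)$. The $i$-th generator of $\mathcal S_{\psi_v}=(\mathbb Z/2)^k$ pairs with $\pi_p$ as $(-1)^{p_i}$, up to a sign independent of $p$. A similitude with $\mu<0$ replaces each $p_i$ by $b_i-p_i$. Two facts follow.

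**(R1)** *Every character of $\mathcal S_{\tilde\psi}$ is attained on $\Pi_v$.* Indeed, $\mathcal S_\psi$ injects into $\mathcal S_{\psi_v}$, and all characters of $\mathcal S_{\psi_v}$ are attained.

**(R2)** *At most one member of $\Pi_v$ is not fixed by $\mathrm{sgn}_v$. If there is one, then $X(\phi_{\psi_u})=1$ at every finite place $u$.* Such a member restricts irreducibly to $G(F_v)$, which requires $p_i=b_i/2$ for all $i\geq 1$. The only summand of $\psi$ with odd-dimensional $SL_2$-factor is then a character times $\nu_{b_0}$. This character is trivial since $\det\psi=1$. So the exponent-zero part of $\phi_{\psi_u}$ is the trivial character.

### Products

The iterated elliptic endoscopic groups of $\tilde G$, including twisted ones, have the form
$$\tilde H=\{(g_j)\in\textstyle\prod\tilde G_j:\mu(g_1)=\mu(g_2)=\cdots\},\qquad H=\prod G_j,$$
with each $G_j$ symplectic or even orthogonal. Their data lift those of the classical groups, and transfer is compatible with restriction to a subgroup with the same derived group. See [X16, §3], [X18, §2] and [X21, §2].

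Let $\psi=\prod\psi_j$ be a local parameter of $H$, and let $s\in\mathcal S_{\tilde\psi}$. We define a space $E(\psi,s)$ in two cases.

- *Finite places.* Let $\Pi_{\tilde\psi}$ consist of the constituents of $\bigotimes\Pi_{\tilde\psi_j}$ restricted to $\tilde H(F)$. Let $E(\psi,s)$ be spanned by the twists of $\sum\langle ss_\psi,\tilde\pi\rangle\tilde\pi$.
- *Real places, for parameters derived from a cohomological one.* We use only test functions supported where $\mu>0$. With the central character fixed, this amounts to restricting virtual characters to $H(\mathbb R)$. Let $E(\psi,s)$ be the line spanned by $\sum\langle ss_\psi,\pi\rangle\pi$.

**Lemma 3.** *In both cases:*

*(a) Every stable virtual character of $\tilde H$ lying over $\Pi_\psi$ belongs to $E(\psi,1)$.*

*(b) If $(\tilde H',\psi')$ corresponds to $(\psi,s)$, transfer maps $E(\psi',1)$ into $E(\psi,s)$.*

*Proof at a finite place.* (a) We may assume $\Theta$ has the same character on $Z(F)$ as $\Theta_{\tilde\psi}$. Being stable, $\Theta$ is invariant under conjugation by $\prod\tilde G_j(F)$. By Clifford theory, it is a combination of restrictions of tensor products $\bigotimes\tilde\pi_j$ lying over $\Pi_\psi$. The fibre $\mu=a$ in $\tilde H(F)$ is the product of the fibres in the groups $\tilde G_j(F)$, and on it $\Theta$ is stable in each variable.

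Suppose a virtual character $\Theta_j$ over $\Pi_{\psi_j}$ is stable on the fibre $\mu=a$. Twisting a constituent only rescales it there, so we may assume $\Theta_j$ has a central character. Then $|X|^{-1}\sum_{\omega\in X}\omega(a)\,\Theta_j\otimes\omega$ equals $\Theta_j$ where $\mu\in aF^{\times2}$ and vanishes elsewhere. It is therefore stable. By Theorem A, $\Theta_j$ is a multiple of $\Theta_{\tilde\psi_j}$ on the fibre.

Hence $\Theta=(\beta\circ\mu)\,\Theta_{\tilde\psi}$ for a function $\beta$ on the finite group $\mu(\tilde H(F))/F^{\times2}$. Expanding $\beta$ in characters proves (a).

(b) Write $s=(s_j)$. Take the product of the $\alpha(s_j)$-twisted identities for the groups $\tilde G_j$ [X24, Theorem 6.4(3)], and restrict it to $\tilde H(F)$. Xu's normalized intertwining operator acts on each $H$-constituent $\pi$ by $\langle ss_\psi,\pi\rangle$. By (1), this scalar is constant on each $\tilde H$-constituent. This gives (b), since changing the lifted $L$-embedding only introduces a twist.

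*Proof at a real place.* Part (b) is Arthur's identity for $H$. For (a), the packets of $H$ are again Adams–Johnson packets [AMR]. On an orthogonal factor, $\theta_0$ moves the infinitesimal character, which has no zero entry. So we may work with a single packet before symmetrization.

On a compact Cartan subgroup, the Weyl numerator of a member is a sum of terms $\pm e^{w\xi}$. Here $\xi$ is the regular infinitesimal character, and $w$ runs over the double coset in the Weyl group that indexes the member [AJ]. Distinct members have disjoint double cosets. The numerator of a stable combination is skew under the full Weyl group. So if one coefficient vanishes, all do, and the stable combinations form a line. $\square$

## 7. The trace formula and Theorem C

Let $F$ be a number field. Decompose the discrete part of the trace formula for $\tilde H$ according to the image $c$ of the Satake parameters in $\prod GL_{N_j}(\mathbb C)$ at almost all places. We suppress central characters and the archimedean parameter $t$ of [Ar]. The stabilization [Ar, §3.3], [X18, §5] reads
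$$I^{\tilde H}_c(f)=S^{\tilde H}_c(f)+\sum_{\tilde H'\ne\tilde H}\iota(\tilde H,\tilde H')\sum_{c'\mapsto c}S^{\tilde H'}_{c'}(f'),\tag{8}$$
where $S_c^{\tilde H}$ is stable at each place.

By restriction to $H$ and its Levi subgroups, and Arthur's classification, $I_c^{\tilde H}=0$ unless $c=c(\psi)$ for a global parameter $\psi$ of $H$. By induction, (8) gives the same for $S_c^{\tilde H}$. We write $I_\psi$ and $S_\psi$ accordingly.

Let $\psi$ be discrete. By the Jacquet–Shalika theorem, no proper Levi subgroup contributes to $I_\psi$. So $I_\psi$ is the trace on $L^2_{\mathrm{disc},\psi}$, and its local constituents lie over the packets $\Pi_{\psi_v}$. By the same theorem, the endoscopic terms come from partitions of the summands of $\psi$. Thus they are indexed by finitely many pairs $(\tilde H',\psi')$, with $\psi'$ discrete, corresponding to elements $s\in\mathcal S_{\tilde\psi}$.

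Let $V$ be a finite set of places covered by Lemma 3. Let $U\supset V$ be a finite set outside which all data, including the iterated endoscopic data, are unramified. Use test functions that are spherical outside $U$. By Harish-Chandra's finiteness theorem, $I_\psi$ is then a finite sum of characters.

Let $K^V$ be the span of the irreducible characters of $\tilde H(\mathbb A^V)$ unramified outside $U$. Put $E_V(s)=\bigotimes_{v\in V}E(\psi_v,s)$.

**Proposition 4.** *We have $S_\psi\in E_V(1)\otimes K^V$ and $I_\psi\in\sum_{s\in\mathcal S_{\tilde\psi}}E_V(s)\otimes K^V$.*

*Proof.* Induct on $\dim H$. The term of (8) attached to a proper $(\tilde H',\psi')$ lies in $E_V(s)\otimes K^V$. At $V$ this follows from the induction hypothesis and Lemma 3(b). Outside $V$ it follows from the fundamental lemma and the fact that stable virtual characters transfer to virtual characters.

By (8), $S_\psi$ is therefore a finite combination of characters lying over $\Pi_{\psi_v}$ at each $v\in V$. It is stable in each variable. Lemma 3(a) gives the first assertion, and (8) then gives the second. $\square$

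**Proof of Theorem C.** We prove slightly more. For cohomological $\psi$, we allow $V$ to contain real places $v$, provided $X_v\subset X'$ for each of them.

Let $\Pi_V$ be the product of the local packets and $X_V=\prod_{v\in V}X_v$. Put $\Theta_s=\sum_{\varpi\in\Pi_V}\langle ss_\psi,\varpi\rangle\varpi$. Take $U$ so large that $\sigma$ is unramified outside it. The coefficient of $\sigma$ in Proposition 4 gives
$$\sum_\varpi m(\varpi\otimes\sigma)\,\varpi=\sum_{s\in\mathcal S_{\tilde\psi}}\sum_{x\in X_V}c(s,x)\,\Theta_s\otimes x$$
for some constants $c(s,x)$. This identity holds where $\mu_v>0$ at the real $v\in V$.

On each side, add up the coefficients of the members of the orbit $X'\tilde\pi$. This operation is well defined on the restricted characters: the kernel of restriction is spanned by the differences $\varpi-\varpi\otimes\mathrm{sgn}_v$, and $\mathrm{sgn}_v\in X'$.

The packet $\Pi_V$ meets each $X_V$-orbit at most once, and $X(\tilde\pi)\subset X'$. We obtain
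$$\sum_{\varpi\in X'\tilde\pi}m(\varpi\otimes\sigma)=\sum_{s\in\mathcal S_{\tilde\psi}}\langle ss_\psi,\tilde\pi\rangle\sum_{x\in X'}c(s,x).$$
The same formula holds for $\tilde\pi'$, with the same right side. $\square$

## 8. Proof of Theorem D

Choose any packet $\Pi=\bigotimes'\Pi_v$ with central character $\tilde\zeta$, containing an unramified representation at almost all places. Any two choices differ by an element of $X$. Call $\tilde\pi\in\Pi$ *relevant* if $\langle\cdot,\tilde\pi\rangle=\epsilon_\psi$ on $\mathcal S_{\tilde\psi}$. Below, *automorphic* means occurring in $L^2_{\mathrm{disc},\psi}$.

The next lemma is due to Xu for generic parameters [X18, §5], building on work of Hiraga and Saito. We adapt his argument.

**Lemma 5.** *If $\tilde\pi$ is not relevant, no member of $X\tilde\pi$ is automorphic. If it is relevant, the automorphic members form one $Y$-orbit. Each has multiplicity $d=[Y(\tilde\pi):\alpha(\mathcal S_\psi)]$, where $Y(\tilde\pi)=Y\cap X(\tilde\pi)$.*

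*Proof.* Put $B=\mathbb A^\times/\mathbb A^{\times2}$ and $A=F^\times/F^{\times2}$. Then $A$ is discrete and cocompact in $B$, with annihilator $Y$. By [X18, Lemma 5.3],
$$L^2_{\mathrm{disc},\psi}(\tilde G,\tilde\zeta)=\operatorname{Ind}_{\tilde G(F)Z(\mathbb A)G(\mathbb A)}^{\tilde G(\mathbb A)}L^2_{\mathrm{disc},\psi}(G).$$
The inducing space is the multiplicity-free sum of the $\pi\in\Pi_\psi$ with character $\epsilon_\psi$.

The constituents of $\tilde\pi|_{G(\mathbb A)}$ form a torsor under $B/B_1$, where $B_1=X(\tilde\pi)^\perp$ is open. If $\tilde\pi$ is not relevant, none of them is automorphic. Otherwise, by (1), the automorphic ones form a torsor under $B_0/B_1$, where $B_0=\alpha(\mathcal S_\psi)^\perp$. They fall into $[B_0:AB_1]=d$ orbits under $A$.

Each orbit contributes the representation induced from an extension of some $\pi$ to the preimage of $A\cap B_1$. The further extensions to the preimage of $B_1$ form a torsor under the characters of $B_1/(A\cap B_1)$, which are the restrictions of elements of $Y$. Each of these extensions induces irreducibly. So each $A$-orbit contributes one $Y$-orbit in $X\tilde\pi$, with multiplicity one. The multiplicities of the $Y$-orbits therefore add up to $d$. It remains to show that each is divisible by $d$.

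Let $\omega\in Y\setminus\alpha(\mathcal S_\psi)$. The $\omega$-twisted elliptic endoscopic groups of $\tilde G$ lie over the groups $Sp(2n_1)\times SO(2n_2,\omega)$, and $\psi$ factors through none of them. By the vanishing statement in §7 and the twisted stabilization [MW2], [X18, §5],
$$\operatorname{tr}\big(R(\omega)R(f)\mid L^2_{\mathrm{disc},\psi}\big)=0,$$
where $R(\omega)$ is multiplication by $\omega$.

Let $\varpi\in X\tilde\pi$ have multiplicity space $M$. For $\omega\in Y(\tilde\pi)$, let $T_\omega$ act on the constituent $\pi^b$ of $\varpi$ by $\omega(b)$. Then $R(\omega)=T_\omega\otimes r(\omega)$ on $\varpi\otimes M$, for a representation $r$ of the finite group $Y(\tilde\pi)$. Linear independence of twisted characters gives $\operatorname{tr}r=0$ outside $\alpha(\mathcal S_\psi)$. So $r$ is invariant under twisting by the $d$ characters of $Y(\tilde\pi)/\alpha(\mathcal S_\psi)$, and $d$ divides $\dim M$. $\square$

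**Existence.** By Lemma 5, it suffices to twist $\Pi$ so that all its relevant members are automorphic.

Let $\tilde\pi,\tilde\pi'$ be relevant, and let $V$ be the finite set of places where they differ. It contains no complex place. At a real $v\in V$, (R2) gives $X(\tilde\pi_v)X(\tilde\pi'_v)=X_v$. So the form of Theorem C proved in §7 applies and yields:

$(*)$ *If $\tilde\pi$ is automorphic, so is $\tilde\pi'\otimes x$ for some $x\in\prod_{v\in V}X(\tilde\pi_v)$.*

Fix a real place $w$. For $v\ne w$, choose $\tilde\pi^*_v\in\Pi_v$ whose stabilizer is contained in that of every member, taking it unramified for almost all $v$. This is possible by §6 at finite places, and because $|X_v|\le2$ at the others. By (R1), choose $\tilde\pi^*_w$ so that $\tilde\pi^*$ is relevant. By Lemma 5, we may twist $\Pi$ so that $\tilde\pi^*$ is automorphic.

Let $\tilde\pi$ be relevant, and apply $(*)$ starting from $\tilde\pi^*$. The components of $x$ away from $w$ fix $\tilde\pi$. Hence $\tilde\pi$ or $\tilde\pi\otimes\mathrm{sgn}_w$ is automorphic. If $\mathrm{sgn}_w$ fixes $\tilde\pi_w$, then $\tilde\pi$ is automorphic. Call the other relevant members *exceptional*. By (R2), they all have the same component at $w$.

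Let $\tilde\pi,\tilde\pi'$ be exceptional, possibly equal. We claim that $\tilde\pi$ and $\tilde\pi'\otimes\mathrm{sgn}_w$ are not both automorphic. Suppose they were. By $(*)$, $\tilde\pi'\otimes x$ is automorphic for some $x$ supported at finitely many places other than $w$. Lemma 5 gives
$$x\,\mathrm{sgn}_w\in Y\cdot X(\tilde\pi').$$
By (R2), $X(\tilde\pi'_v)=1$ for $v=w$ and for almost all $v$. We would get a Hecke character that is trivial at almost all places and nontrivial at $w$. This is impossible, which proves the claim.

So either all exceptional members are automorphic, or all their twists by $\mathrm{sgn}_w$ are. In the second case, replace $\Pi$ by $\Pi\otimes\mathrm{sgn}_w$. This leaves the other relevant members unchanged, and proves the formula.

**Uniqueness.** Suppose $\Pi$ and $\Pi\otimes x$ both satisfy the formula. Choose $\tilde\pi^*\in\Pi$ as above. Lemma 5 gives $x\in YX(\tilde\pi^*)$, and $X(\tilde\pi^*_v)$ fixes $\Pi_v$ for $v\ne w$. So $\Pi$ is unique up to $Y$ and $\mathrm{sgn}_w$.

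Suppose $F$ has a second real place and $\mathrm{sgn}_w$ moves $\Pi_w$. Then (R1) at the second place produces an exceptional member. By the claim, $\Pi\otimes\mathrm{sgn}_w$ does not satisfy the formula. $\square$
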